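\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=2.5cm]{geometry}
\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\EE{\mathbb E}\def\PP{\mathbb P}
\def\eps{\varepsilon}\def\SG{\mathfrak{gap}}\def\DD{\mathcal E}\def\LL{\mathcal L}
\def\TV{\mathrm{TV}}\def\tmix{t_{\mathrm{mix}}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Sliding walls: Polynomial relaxation of the space-time Ising model up to and at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Localization bounds the relaxation time of a ferromagnet by the exponential of its integrated susceptibility. This is polynomial when the critical behavior is mean-field, but it is stretched-exponential for the exponents expected in three dimensions. We remove the exponential for the Ising model with one continuous direction, which is the path integral of the transverse-field Ising model on $\ZZ^d\times\RR$. For $d=2$ this model is expected to lie in the three-dimensional Ising universality class. For its local heat-bath dynamics, in every dimension, we prove that: (i) throughout the disordered phase the relaxation time is polynomial in the susceptibility, uniformly in the volume and in bounded external fields; (ii) for $d\ge2$, at the critical point, the relaxation time of a sufficiently elongated system is polynomial in its cross-section; (iii) at every coupling, the dynamics started from all-plus reaches the equilibrium magnetization of scale $t^c$ by time $t$. The proofs use no information about critical exponents. They replace covariance bounds under all pinnings by a bound for a single pinning, which follows from translation invariance.
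\end{abstract}

\section{Introduction}
How slow is Glauber dynamics for a ferromagnet near its critical point? The prediction is that the relaxation time is a power of the correlation length, or equivalently of the susceptibility $\chi$. For the Ising model on $\ZZ^d$, polynomial bounds are known in two situations.
\begin{itemize}
\item In the plane, Lubetzky and Sly \cite{LS} proved polynomial mixing at criticality, using crossing estimates.
\item Bauerschmidt and Dagallier \cite{BD} bounded the log-Sobolev constant in terms of the susceptibility, which gives polynomial bounds for $d\ge5$. Chen and Eldan \cite{CE} derived a variant within their framework of localization schemes. For an interaction matrix $J$, their bound on the relaxation time is $\exp(2\|J\|_{\mathrm{OP}}\int_0^1\chi(sJ)\,ds)$ sweeps.
\end{itemize}
If $\chi$ diverges with an exponent $\gamma>1$, the second bound has order $\exp(C\chi^{1-1/\gamma})$. In three dimensions $\gamma$ is expected to be about $1.24$. We know of no polynomial bound in the literature for any model expected to lie in that universality class. This paper proves one, for the strongly anisotropic limit of the Ising model, in which one lattice direction becomes continuous.

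\subsubsection*{The model and its dynamics}
Let $G=(V,E)$ be a graph with $n$ vertices and maximum degree at most $D$. For a coupling $\lambda\ge0$ and a field $g\in\RR^V$, put
$$U(\eta)=\lambda\sum_{xy\in E}\eta_x\eta_y+\sum_x g_x\eta_x,\qquad \eta\in\{-1,1\}^V .$$
A configuration $\sigma$ assigns to each $x\in V$ a \emph{worldline} $\sigma_x:\RR/\beta\ZZ\to\{-1,1\}$. Here $\beta\geq 3$ is an integer. The \textbf{space-time Ising model} is obtained from independent worldlines that flip at rate one, by weighting with $\exp(\int U(\sigma(u))\,du)$. It is the path integral of $\mathrm{Tr}\,e^{-\beta H}$ for the transverse-field Hamiltonian $H=-U(Z)-\sum_xX_x$, where $X_x,Z_x$ are Pauli matrices.

The \textbf{worldline dynamics} resamples each block $B_{x,k}=\{x\}\times(k-1,k+1)$, $k\in\ZZ$, at rate one from its conditional law. We write $P_t$ for its semigroup, $\SG$ for its spectral gap and $\tmix(\eps)$ for its worst-case total-variation mixing time.

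Let $c_G(x,y,u)$ be the two-point function at zero field on $G\times\RR$. Define the \textbf{susceptibility}
$$\chi_G=\max_x\sum_y\int_\RR c_G(x,y,u)\,du .$$
An isolated worldline has susceptibility $1$, so $\chi_G\ge1$ by Griffiths' inequality.

\subsubsection*{Summary of results}
\begin{theorem}\label{thm:main}
Suppose that every ball of radius $r\ge1$ in $G$ has at most $Ar^d$ vertices, where $A\ge1$ and $d\ge0$. Suppose also that $\|g\|_\infty\le1$. There is a constant $C$, depending only on $D$, $d$ and an upper bound for $\lambda$, such that whenever $\beta\ge C\chi_G\log(2A\chi_G)$,
$$\SG^{-1}\le C(A\chi_G)^C,\qquad \tmix(\eps)\le C(A\chi_G)^C\log(n\beta/\eps)\quad(0<\eps<1).$$
\end{theorem}

Let $\chi(\lambda)$ be the supremum of $\chi_G$ over finite subgraphs of $\ZZ^d$, and let $\lambda_c=\sup\{\lambda:\chi(\lambda)<\infty\}$. By \cite{BG}, this is also the threshold for spontaneous magnetization.

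\begin{corollary}[Disordered phase]\label{cor:sub}
Let $\lambda<\lambda_c$. For every finite $G\subset\ZZ^d$, every $\|g\|_\infty\le1$ and every $\beta\ge C\chi(\lambda)\log(2\chi(\lambda))$, we have $\SG^{-1}\le C\chi(\lambda)^C$. Here $C$ depends only on $d$.
\end{corollary}
Testing with the total magnetization shows that $\SG^{-1}\ge c\chi(\lambda)$ in large boxes at zero field. So the relaxation time lies between two powers of the susceptibility, and in this sense the dynamical critical exponent is finite.

\begin{corollary}[Critical point]\label{cor:crit}
Let $d\ge2$ and $\lambda\le\lambda_c$. For every $G\subset\ZZ^d$ with $n$ vertices, every $\|g\|_\infty\le1$ and every $\beta\ge Cn^3\log(2n)$, we have $\SG^{-1}\le Cn^C$ and $\tmix(\eps)\le Cn^C\log(\beta/\eps)$. Here $C$ depends only on $d$.
\end{corollary}

\begin{remark}
Any graph satisfies the growth assumption with $A=n$ and $d=0$. If $\Delta$ is the spectral gap of $H$ at zero field, then $c_G(x,y,u)\le e^{-\Delta|u|}$, so $\chi_G\le2n/\Delta$. Hence on every bounded-degree graph, path-integral Monte Carlo for a ferromagnet relaxes in time polynomial in $n/\Delta$, once $\beta$ is polynomially large.
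\end{remark}

The last result also covers the ordered phase. Let $m(R)$ be the zero-field magnetization at the center of $\{x\in\ZZ^d:\|x\|_1\le R\}\times(-R,R)$ with plus boundary conditions. It decreases to the spontaneous magnetization as $R\to\infty$.

\begin{theorem}[Every coupling]\label{thm:all}
For every $d\ge1$ and $\lambda>0$ there are $c,C>0$ with the following property. Let $G\subset\ZZ^d$ be finite, let $g=0$ and let $1\le t\le\beta$. Start the dynamics from the all-plus configuration. Then at time $t$ the expected spin at any point is at most $m(t^c)+Ct^{-c}$.
\end{theorem}

\subsubsection*{What is not proved}
We do not settle the problem for the isotropic lattice $\ZZ^3$. The continuous direction is essential in Lemma \ref{lem:slide}; see Remark \ref{rmk:lattice}. At the critical point we need $\beta$ to be a power of the cross-section, so cubic boxes are not covered. The exponents are far from the predicted ones, and we do not prove a log-Sobolev inequality.

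\subsection{Review of the ideas}
\begin{itemize}
\item \textbf{One pinning suffices.} The schemes of \cite{CE} require a covariance bound for the measures that a localization process can reach. For monotone dynamics we may instead dominate the chain by one in which a slab is pinned to minus and then slowly released. We only need to show that the dynamics forgets the release of each thin layer.
\item \textbf{Translation gives the estimate.} Put a minus wall on the left and a plus wall on the right. Advancing the left wall lowers the measure and advancing the right wall raises it. The two resulting measures are translates of one another, and a short translation can be performed by local moves. For an increasing function the two effects have the same sign, so each is bounded by the Dirichlet form. This step uses no decay of correlations.
\item \textbf{Annealing in the field.} Sliding walls controls the chain started from all-minus inside a plus box. This gives a weak Poincar\'e inequality at every value of the external field. Lowering the field from a large value then controls the chain started from all-plus. Here we use the absence of a first-order transition along the way.
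\item \textbf{Removing the volume.} Polynomial mixing in boxes slightly larger than the correlation length gives a uniform gap, by a doubling argument.
\end{itemize}

\subsection{Related techniques}
\subsubsection*{Monotone dynamics}
Domination by boxes with extreme boundary conditions, and the doubling argument, are due to Holley, Aizenman--Holley and Martinelli--Olivieri \cite{Hol,AH,MO}. Changing the boundary condition during the evolution is a standard tool at low temperature \cite{MT}. Polynomial mixing of the planar model with plus boundary was recently proved by Ganguly and Gheissari \cite{GG}. For the status of that question in higher dimensions, see \cite{GS}.

\subsubsection*{Annealing and symmetry}
Chaining weak Poincar\'e inequalities along an annealing path is the method of \cite{HMRW}. As in \cite{BD,CE}, external fields are handled by the inequality of Ding, Song and Sun \cite{DSS}. Our translation estimate is a canonical-path argument. It is inspired by the use of the translation mode in the stability theory of reaction-diffusion equations \cite{Mat}, and by reptation Monte Carlo \cite{BM}.

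\subsubsection*{Path-integral Monte Carlo}
Worldline dynamics has been analyzed on trees \cite{MW} and for one-dimensional chains \cite{CH}. For general stoquastic Hamiltonians, a spectral gap does not imply rapid mixing \cite{Has}. Ferromagnets without conflicting fields can be simulated efficiently through a different representation \cite{Bra}, which does not bound the spin dynamics. Recent algorithmic work on these models includes \cite{Man,Vuo}.

\subsection*{Summary of notation}
\begin{itemize}
\item $K=1+\lambda D+\|g\|_\infty$. Thus $|U|\le nK$.
\item $\sigma_z=\sigma_x(u)$ for $z=(x,u)$. The constant configurations are $\oplus$ and $\ominus$.
\item A \emph{test function} is an increasing measurable function with values in $[0,1]$.
\item Constants $c,C$ depend only on $D$, $d$ and an upper bound for $\lambda$, and may change from line to line.
\end{itemize}

\section{Windows and their associated dynamics}
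For an integer $T\ge2$, let $\mu_g^{-+}$ be the model on the \emph{window} $V\times(0,T)$, with all spins equal to $-1$ at time $0$ and to $+1$ at time $T$. Define $\mu_g^{++}$, $\mu_g^{+-}$ and $\mu_g^{--}$ in the same way.

Let $\LL$ be the product over $x\in V$ of the measures $\sum_kdu_1\cdots du_k$ on ordered jump times, restricted to the parity allowed by the boundary condition. Each window measure has density proportional to $e^{S(\sigma)}$ with respect to $\LL$, where $S(\sigma)=\int U(\sigma(u))\,du$. Its normalizing constant is an entry of $e^{-TH}$. Changing $\sigma$ on a subset of $V\times(0,T)$ of total length $\delta$ changes $S$ by at most $2K\delta$.

The dynamics in a window uses the blocks $B_{x,k}$ with $0\le k\le T$, intersected with the window. Let $\EE_Bf$ be the conditional expectation of $f$ given the configuration outside $B$. The Dirichlet form is
$$\DD(f)=\sum_B\|f-\EE_Bf\|_{L^2}^2 .$$

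\subsection{Correlation inequalities}
All of these measures are limits, as $\delta\to0$, of ferromagnetic Ising models on $V\times\delta\ZZ$. The horizontal coupling is $\lambda\delta$, the field is $g\delta$ and the vertical coupling is $\frac12\log(1/\delta)$. The following classical facts pass to the limit; see \cite{BG} for background.
\begin{itemize}
\item[(F1)] \textbf{Monotonicity.} Conditional laws increase stochastically with the boundary condition and with the field. Pinning a region to plus raises them, and pinning it to minus lowers them. Consequently $P_t$ preserves test functions, and the dynamics is monotone under the same three changes.
\item[(F2)] \textbf{Griffiths and GHS.} If all fields are nonnegative and the boundary is plus or free, then correlations are nonnegative and increase with couplings and fields. In this range the magnetization is a concave function of an added uniform field.
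\item[(F3)] \textbf{Ding--Song--Sun} \cite[Theorem 1.1]{DSS}. Pin a set to plus, or pin it to minus. Under arbitrary fields and pinnings elsewhere, the resulting difference in $\EE\sigma_z$ is at most its value without those fields and pinnings.
\item[(F4)] \textbf{Simon--Lieb} \cite{Sim,Lie}, in the form given in \cite{DCT}. Consider a zero-field system with plus boundary. Let $Q=W\times I$ be a region inside it, where $I$ is an interval, and let $z\in Q$. Then
$$\langle\sigma_z\rangle\le\lambda\!\!\sum_{\substack{y\in W,\ y'\notin W\\ y\sim y'}}\int_I\langle\sigma_z\sigma_y(v)\rangle_Q\langle\sigma_{y'}(v)\rangle\,dv+\sum_{y\in W}\sum_{v\in\partial I}\langle\sigma_z\sigma_y(v)\rangle_Q\langle\sigma_y(v)\rangle ,$$
where $\langle\cdot\rangle_Q$ has free boundary. In a system without a plus boundary, the same holds with each one-point function $\langle\sigma_\cdot\rangle$ replaced by $\langle\sigma_\cdot\sigma_{z'}\rangle$, for $z'$ outside the closure of $Q$.
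\end{itemize}

\subsection{From closeness in mean to coalescence}
Two stochastically ordered measures have a coupling that is both monotone and maximal. To construct it, remove their common part and apply Strassen's theorem to the remainders. Such couplings can be chosen measurably \cite{KKO}. We use them at each update to couple two copies $X_t\ge Y_t$ of the same dynamics. Call $\{x\}\times[k,k+1)$ a \emph{cell}.

\begin{lemma}\label{lem:coal}
Suppose that $\EE[X_s(z)-Y_s(z)]\le w(s)$ for all $z$ and $s$. Put
$$\bar w(t)=e^{-t}+\int_0^te^{-(t-s)}w(s)\,ds .$$
Then the two copies differ in any given cell at time $t$ with probability at most $C\bar w(t)$. The constant does not depend on $g$.
\end{lemma}
\begin{proof}
Say that an update \emph{fails} if it leaves the copies different inside its block. Suppose the copies agree at the two endpoints of the block. Let $\delta$ be the total length, along the block, on which the neighboring worldlines disagree. The two conditional densities then have ratio within $e^{\pm4\lambda\delta}$, so the update fails with probability at most $4\lambda\delta$. Hence a given block has failures at expected rate at most $Cw(s)$ at time $s$.

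Now suppose that the copies differ in $\{x\}\times[k,k+1)$ at time $t$. One possibility is that $B_{x,k}$ was never updated. Otherwise $B_{x,k}$ or $B_{x,k+1}$ failed at some time $s$, and $B_{x,k}$ was not updated during $(s,t]$. Summing the probabilities of these events gives the claim.
\end{proof}

We will repeatedly use the following consequence of the definition of $\bar w$:
\begin{equation}\label{eq:wbar}
w\le2\ \text{ and }\ w(s)\le a\ \text{ for }s\ge t\qquad\Longrightarrow\qquad\bar w(2t)\le3e^{-t}+a .
\end{equation}

\section{Sliding a wall}
In this section $G$, $\lambda$ and $g$ are arbitrary. For $0\le a<T$, let $\mu_a$ be $\mu^{-+}_g$ conditioned to be minus on $V\times(0,a]$. This is the model on $(a,T)$ with a minus wall at $a$. Let $P^a_t$ and $\DD_a$ be the corresponding dynamics and Dirichlet form.

\begin{lemma}\label{lem:slide}
Let $0<\ell\le1$, $0\le a\le T-\ell$ and $0<s\le\ell/(100nK^2T)$. For every bounded increasing function $f$,
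$$\mu_a(f)-\mu_{a+s}(f)\le5\sqrt{2nT\,\DD_a(f)} .$$
\end{lemma}
\begin{proof}
Write $T'=T-a$, and let $N(\sigma)$ be the total number of jumps.

\emph{Step 1: the number of jumps.} If each jump is given weight $\gamma$, the partition function lies between $e^{-nKT'}\sinh(\gamma T')^n$ and $e^{nKT'}\sinh(\gamma T')^n$. Comparing $\gamma=2$ with $\gamma=1$ gives
$$\mu_a(2^N)\le e^{2nKT'}(2\cosh T')^n\le e^{4nKT}.$$
By Jensen's inequality,
\begin{equation}\label{eq:jumps}
\mu_a(N)\le6nKT,\qquad \mu_a(e^{\alpha N})\le e^{6\alpha nKT}\quad(0\le\alpha\le\log2).
\end{equation}
Let $p$ be the $\mu_a$-probability that there is no jump in $(a,a+s]$. Rescaling an interval of length $T'-s$ to length $T'$ gives
$$p=\mu_a\Big[(1-s/T')^N\exp\Big(sU(-1,\dots,-1)-\frac s{T'}\int_a^TU(\sigma(u))\,du\Big)\Big].$$
By Jensen's inequality and \eqref{eq:jumps}, $p\ge\exp(-2snK-12snKT/\ell)\ge\frac12$.

\emph{Step 2: a local path to the translate.} Draw $\sigma^0\sim\mu_{a+s}$. Go through the $J=n(T+1)$ pairs $(x,k)$, line by line, with $k=0,\dots,T$ in increasing order. At step $(x,k)$, take the jumps of line $x$ whose original times lie in $(k-\frac12,k+\frac12]$, and move them to the left by $s$. This produces configurations $\sigma^1,\dots,\sigma^J$. Since $s<\frac12$, each step changes the configuration only inside $B_{x,k}$.

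The map $\sigma^0\mapsto\sigma^j$ preserves the order and the number of jumps on each line. It is injective and is a piecewise translation, so it preserves $\LL$. It changes the configuration on a set of total length at most $sN$. The law of $\sigma^j$ therefore has a density $\rho_j\le p^{-1}e^{2KsN}$ with respect to $\mu_a$. By \eqref{eq:jumps},
$$\|\rho_j\|_{L^2(\mu_a)}^2\le4e^{24K^2snT}\le6 .$$
If step $j$ uses the block $B$, then $\EE_Bf(\sigma^j)=\EE_Bf(\sigma^{j-1})$. Hence
$$\EE f(\sigma^j)-\EE f(\sigma^{j-1})=\int(f-\EE_Bf)(\rho_j-\rho_{j-1})\,d\mu_a\le5\|f-\EE_Bf\|_{L^2(\mu_a)} .$$
Each block is used once. Summing over $j$ and applying Cauchy--Schwarz gives
$$\EE f(\sigma^J)-\mu_{a+s}(f)\le5\sqrt{2nT\,\DD_a(f)} .$$

\emph{Step 3: the sign.} The configuration $\sigma^J$ is $\sigma^0$ translated by $s$. Since $U$ does not depend on time, its law is $\mu_a$ conditioned to be plus on $V\times[T-s,T)$. By (F1), $\EE f(\sigma^J)\ge\mu_a(f)$, and the lemma follows.
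\end{proof}

\begin{remark}\label{rmk:lattice}
On the isotropic lattice the shortest translation has length one. The densities $\rho_j$ in Step 2 are then exponentially large in the cross-section. This is the obstacle to extending our results to $\ZZ^3$.
\end{remark}

\begin{proposition}\label{prop:wall}
For $0<\eps<1$ there is $t_1\le C(nTK/\eps)^C$ such that, for all $t\ge t_1$ and all test functions $F$,
$$P^0_tF(\ominus)\ge\mu^{-+}_g(F)-\eps .$$
\end{proposition}
\begin{proof}
Set $\ell=\eps/(12nK)$ and $J=\lceil100nK^2T^2/\ell\rceil$. Put $a_j=(T-\ell)(1-j/J)$ for $0\le j\le J$. We release the minus wall through the positions $a_j$, waiting for a time $\tau$ at each.

At $a_0$, the free part of each line has length $\ell$, and every update that touches it resamples all of it. Couple two copies of the dynamics. As in Lemma \ref{lem:coal}, each update fails with probability at most $4K\ell$. Considering the last update of each line, we get
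$$P^0_\tau F(\ominus)\ge P^{a_0}_\tau F(\ominus)\ge\mu_{a_0}(F)-\eps_0,\qquad\eps_0=n(e^{-\tau}+4K\ell).$$

The spectral theorem gives $\DD_a(P^a_\tau F)\le1/(8e\tau)$. The function $P^{a_j}_\tau F$ is increasing and $a_{j-1}-a_j\le\ell/(100nK^2T)$. So Lemma \ref{lem:slide} yields
\begin{equation}\label{eq:step}
\mu_{a_{j-1}}(P^{a_j}_\tau F)\ge\mu_{a_j}(F)-2\sqrt{nT/\tau}.
\end{equation}

We claim that, for all test functions $F$,
$$P^0_{(j+1)\tau}F(\ominus)\ge\mu_{a_j}(F)-\eps_0-2j\sqrt{nT/\tau}.$$
The case $j=0$ was just proved. For the induction step, apply the claim for $j-1$ to the test function $P^0_\tau F$. By (F1), $P^0_\tau F\ge P^{a_j}_\tau F$ on configurations that are minus on $(0,a_j]$. Now use \eqref{eq:step}.

Take $j=J$ and $\tau=36J^2nT/\eps^2$. Each of the three error terms $ne^{-\tau}$, $4nK\ell$ and $2J\sqrt{nT/\tau}$ is then at most $\eps/3$. Finally, $P^0_tF(\ominus)$ is nondecreasing in $t$.
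\end{proof}

\section{Annealing via the external field}
We turn to a window with plus walls at both ends. For $h\ge0$, write $g+h$ for the field $g$ increased by $h$ at every site. The influence of the left wall on the right half of the window is measured by
$$\theta(g,T)=\sup_{h\ge0}\ \sup_{x\in V,\ u\ge T/2}\Big(\mu^{++}_{g+h}(\sigma_x(u))-\mu^{-+}_{g+h}(\sigma_x(u))\Big).$$

\begin{proposition}\label{prop:box}
Let $M=nTK$. There are $c_0,C>0$ such that if $\theta(g,T)\le c_0M^{-5}$, then the dynamics for $\mu^{++}_g$ satisfies $\tmix(\eps)\le CM^C\log(2/\eps)$.
\end{proposition}
\begin{proof}
Let $\kappa=c/(nT)$, where $c$ is a small constant chosen below, and let $h_0=K+nT/\kappa$. For $0\le h\le h_0$, write $\nu_h=\mu^{++}_{g+h}$ and let $Q^h_t$ be its dynamics. Note that $h_0\le CM^2$.

\emph{Step 1: the chain started from below.} By (F1), $Q^h$ dominates the dynamics with a minus wall on the left. Apply Proposition \ref{prop:wall} to $F=(1+\sigma_z)/2$ with $\eps=c_0M^{-5}$. For $z$ in the right half of the window, this gives
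\begin{equation}\label{eq:below}
\nu_h(\sigma_z)-Q^h_t\sigma_z(\ominus)\le3c_0M^{-5}\qquad\text{for }t\ge t_1,
\end{equation}
where $t_1$ is polynomial in $M$. Time reflection gives the same bound in the left half.

Couple this chain with a stationary copy, and increase $t_1$ if necessary so that $e^{-t_1}\le c_0M^{-5}$. By Lemma \ref{lem:coal} and \eqref{eq:wbar}, at time $\tau=2t_1$,
\begin{equation}\label{eq:tvbelow}
\|\delta_\ominus Q^h_\tau-\nu_h\|_\TV\le\eta:=Cc_0M^{-4}\qquad\text{for all }0\le h\le h_0 .
\end{equation}

\emph{Step 2: a large field.} Compare a configuration with $\oplus$. Minus excursions cannot increase the interaction term. Under $\nu_{h_0}$, an excursion of length $r$ costs at least a factor $e^{-2(h_0-K)r}$ from the field. Summing over excursions gives
$$\nu_{h_0}(\{\oplus\})\ge\exp\Big(-\frac{nT}{2(h_0-K)}\Big)\ge1-\kappa .$$

\emph{Step 3: lowering the field.} Let $J=\lceil2nTh_0\rceil\le CM^3$ and $h_j=h_0(1-j/J)$. Then $d\nu_{h_{j-1}}/d\nu_{h_j}\le e$. Given a test function $F$, put $\varphi=Q^{h_j}_\tau F-\nu_{h_j}(F)$. This function has mean zero under $\nu_{h_j}$. By monotonicity and \eqref{eq:tvbelow}, it is everywhere at least $-\eta$. Therefore
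$$\nu_{h_{j-1}}(\varphi)\le e\,\nu_{h_j}(\varphi_+)=e\,\nu_{h_j}(\varphi_-)\le e\eta .$$
By (F1), $Q^0_\tau F\le Q^{h_j}_\tau F$. Starting from Step 2, induction on $j$ as in Proposition \ref{prop:wall} gives
$$Q^0_{j\tau}F(\oplus)\le\nu_{h_j}(F)+\kappa+je\eta\qquad\text{for all test functions }F .$$
Choose $c_0$ small enough, in terms of $c$, that $Je\eta\le\kappa$. Together with \eqref{eq:tvbelow}, this shows that
$$Q^0_t\sigma_z(\oplus)-Q^0_t\sigma_z(\ominus)\le6\kappa\qquad\text{for all $z$ and all }t\ge J\tau .$$

\emph{Step 4: coalescence.} Couple the chain started from any configuration with the chain started from $\oplus$. By Lemma \ref{lem:coal} and \eqref{eq:wbar}, they differ at time $2J\tau$ with probability at most $CnT(3e^{-J\tau}+6\kappa)$. This is at most $1/8$ when $c$ is small. Any two initial states thus give laws within total variation $1/4$ at that time. Submultiplicativity of this distance completes the proof.
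\end{proof}

By spin-flip symmetry, the proposition also applies to $\mu^{--}_g$ when $\theta(-g,T)\le c_0M^{-5}$.

\section{Applications}
\subsection{Relaxation time polynomial in the susceptibility}
Let $b(R)$ be the largest zero-field magnetization at the center of a region $B_G(x,R)\times(-R,R)$ in $G\times\RR$ with plus boundary. Here $B_G(x,R)$ is the graph ball. The following standard estimate is proved in Appendix \ref{app}.
\begin{lemma}\label{lem:decay}
We have $b(R)\le e\cdot\exp(-R/(C\chi_G))$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Define
$$w(t)=\sup_z\big(P_t\sigma_z(\oplus)-P_t\sigma_z(\ominus)\big),$$
which is nonincreasing, and let $\bar w$ be as in Lemma \ref{lem:coal}. Set $R=\lceil C_1\chi_G\log(C_1A\chi_G)\rceil$, where $C_1$ is a large constant. The hypothesis on $\beta$ allows us to assume that $\beta>2R$.

\emph{Step 1: a finite-size estimate.} Let $z=(x,u)$ with $u\in[k,k+1)$, and consider the box $B_G(x,R)\times(k-R,k+R)$. Pinning everything outside the box to plus, or to minus, gives a window with $T=2R$ and at most $AR^d$ lines. The lateral boundary acts as a time-independent field of size at most $\lambda D$. Thus $M\le CAR^{d+1}$.

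By (F3) and (F2), the quantity $\theta$ for this window is at most $2b(R)$, whatever the field. By Lemma \ref{lem:decay}, this is at most $c_0M^{-5}$ when $C_1$ is large. Proposition \ref{prop:box} therefore applies to both boxes. At some time $t_*\le C(AR)^C$, each box dynamics is within total variation $2^{-R}$ of its equilibrium. We may take $t_*\ge R$.

By (F1), the chain from $\oplus$ lies below the plus-box chain, and the chain from $\ominus$ lies above the minus-box chain. By (F3), the two equilibrium means at $z$ differ by at most $2b(R-1)$. So $w(t_*)\le2b(R-1)+4\cdot2^{-R}$. With $t_0=2t_*$, \eqref{eq:wbar} gives
\begin{equation}\label{eq:seed}
t_0\le C(AR)^C,\qquad\bar w(t_0)\le Ce^{-R/(C\chi_G)} .
\end{equation}

\emph{Step 2: doubling.} Couple the chains started from $\oplus$ and $\ominus$. An update can spread a disagreement only to a bounded number of nearby cells. The probability of a chain of $j$ successive such updates ending at a given cell within time $t$ is at most $(Ct)^j/j!$. So there is a constant $C_2$ with the following property for $t\ge1$. If at time $t$ the copies agree on all cells within distance $C_2t$ of $z$, then they agree at $z$ throughout $[t,2t]$, except with probability $e^{-2t}$.

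There are at most $CAt^{d+1}$ such cells. By Lemma \ref{lem:coal}, the copies differ on one of them with probability at most $CAt^{d+1}\bar w(t)$. Whatever the states at time $t$, the expected difference at $z$ after a further time $s$ is at most $w(s)$. Hence
$$w(t+s)\le CAt^{d+1}\bar w(t)\,w(s)+2e^{-2t},\qquad0\le s\le t .$$
Since $\bar w(t)\ge e^{-t}$, it follows that
$$\bar w(2t)=e^{-t}\bar w(t)+\int_0^te^{-(t-s)}w(t+s)\,ds\le C_3At^{d+1}\bar w(t)^2 ,$$
with $C_3\ge1$. The function $a(t)=2^{d+1}C_3At^{d+1}\bar w(t)$ therefore satisfies $a(2t)\le a(t)^2$. By \eqref{eq:seed}, $a(t_0)\le1/e$ when $C_1$ is large. Thus $\bar w(2^jt_0)\le e^{-2^j}$ for all $j\ge0$.

\emph{Step 3: conclusion.} Apply Lemma \ref{lem:coal} to the chain from $\oplus$ and the chain from any other state. There are $n\beta$ cells, so the worst-case distance to equilibrium at time $2^jt_0$ is at most $Cn\beta e^{-2^j}$. This distance is nonincreasing in time. It is therefore at most $Cn\beta e^{-t/(2t_0)}$ for every $t\ge t_0$.

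This gives the mixing bound, since $t_0\le C(A\chi_G)^C$. For a reversible chain, the spectral theorem applied to bounded functions then gives $\SG\ge1/(2t_0)$.
\end{proof}

Corollary \ref{cor:sub} follows, since $\chi_G\le\chi(\lambda)$ and we may take $A=3^d$.

\subsection{The critical point}
\begin{proof}[Proof of Corollary \ref{cor:crit}]
By Theorem \ref{thm:main} with $A=n$ and growth exponent $0$, it suffices to show that $\chi_G\le Cn^3$. The function $c_G$ is increasing and continuous in $\lambda$. So it is enough to prove this uniformly over $\lambda\in[\lambda_c/2,\lambda_c)$.

We use Bj\"ornberg's infrared bound \cite{Bjo}. On the space-time torus of even side $L$, it bounds the Fourier transform of the two-point function at $(k,\omega)\ne0$ by $C/(|k|^2+\omega^2)$, for $k\in(-\pi,\pi]^d$. For $\lambda<\lambda_c$, the zero mode stays bounded as $L\to\infty$. Indeed, the iteration in the proof of Lemma \ref{lem:decay} also gives exponential decay of the two-point function on large tori.

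The spectral representation shows that $c_G(x,x,u)$ is decreasing in $u\ge0$. Compare with the torus by (F2), and let $L\to\infty$. For $u\ge1$ we obtain
$$c_G(x,x,u)\le\frac1{u^2}\int_0^u\!\!\int_0^uc_G(x,x,v-v')\,dv\,dv'\le C\int_\RR\int_{[-\pi,\pi]^d}\frac{\min\{1,(u\omega)^{-2}\}}{|k|^2+\omega^2}\,dk\,d\omega\le\frac C{\sqrt u}.$$
The last step uses that the integral over $k$ is at most $C|\omega|^{-1/2}$ when $d\ge2$. By Cauchy--Schwarz in the spectral representation, the same bound holds for $c_G(x,y,u)$.

Let $\Sigma(u)=\max_x\sum_yc_G(x,y,u)$. Then $\Sigma\le n$, and $\Sigma(u_0)\le1/2$ for $u_0=Cn^2$. Applying (F4) across a time slice gives $\Sigma(u+v)\le\Sigma(u)\Sigma(v)$. Hence $\chi_G\le2\int_0^\infty\Sigma(u)\,du\le4nu_0$.
\end{proof}

\subsection{Equilibration at every coupling}
In the ordered phase, a positive field takes the place of the bound on the susceptibility.
\begin{lemma}\label{lem:field}
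Suppose that $g_x\ge h_*>0$ for all $x$, and let $r=Cn^2K/h_*$ with $C$ large. Then $\theta(g,T)\le2\cdot2^{-\lfloor T/(2r)\rfloor}$.
\end{lemma}
The proof is in Appendix \ref{app}.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $R$ be a large integer and set $h_*=R^{-d-2}$. Fix $z=(x,u)$. Add the field $h_*$, and pin to plus all lines at $\ell^1$-distance greater than $R$ from $x$. Also pin to plus everything outside a window of length $T=2R\lceil r\rceil$ whose midpoint is within distance $1$ of $u$. Here $r$ is given by Lemma \ref{lem:field} for the remaining lines. These changes raise the chain started from $\oplus$.

We have $M\le R^C$ and $\theta\le2\cdot2^{-R}$. By Proposition \ref{prop:box}, the modified chain is within total variation $1/R$ of its equilibrium after time $R^C$.

By (F1) and (F2), the equilibrium mean at $z$ is at most the magnetization at the center of the region that defines $m(R)$, with the added field $h_*$. That region has volume $O(R^{d+1})$. The field therefore changes the magnetization by at most $Ch_*R^{d+1}=C/R$.

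Take $R=\lceil t^c\rceil$ with $c$ small. For large $t$, both $T$ and the required time are less than $t$, and in particular the window fits in $\RR/\beta\ZZ$. Bounded values of $t$ are covered by increasing $C$.
\end{proof}

\appendix
\section{Loose ends}\label{app}
\begin{proof}[Proof of Lemma \ref{lem:decay}]
Apply (F4) to $Q=B_G(x,\lfloor r\rfloor)\times(-r,r)$ and $z=(x,0)$. By (F2), the total mass of the boundary kernel is at most
$$\phi_x(r)=\lambda D\!\!\sum_{y:\,\mathrm{dist}(x,y)=\lfloor r\rfloor}\int_\RR c_G(x,y,v)\,dv+2\sum_yc_G(x,y,r).$$
We have $\int_0^\infty\phi_x(r)\,dr\le(1+\lambda D)\chi_G$. So for each $x$ there is $r\le R_0:=e(1+\lambda D)\chi_G$ with $\phi_x(r)\le1/e$. Every boundary point in (F4) is then within distance $R_0+1$ of $z$, in both space and time. By (F2), $b(R)\le e^{-1}b(R-R_0-1)$ for $R>R_0+1$. Iterating this and using $b\le1$ proves the lemma.
\end{proof}

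\begin{proof}[Proof of Lemma \ref{lem:field}]
Fix $h\ge0$ and put $a=h_*+h$, so that all entries of $g+h$ are at least $a$. Consider a window of length $r\ge2$ with field $g+h+\zeta$, where $\zeta\in[-a,0]$. Let $L^+(\zeta)$ and $L^-(\zeta)$ be the log-partition functions with two plus walls and with two minus walls. They are convex, and their derivatives $M^\pm(\zeta)$ are the expected total magnetizations.

All entries of $e^{-H}$ lie between $e^{-n(K+h)}(\sinh1)^n$ and $e^{n(K+h)}(\cosh1)^n$. Applying this to the first and last unit of the window gives
$$|L^+-L^-|\le q:=6n(K+h).$$
By (F2), $M^+$ is concave and nonnegative on $[-a,0]$, and it is at most $nr$. So $M^+(0)-M^+(-\delta)\le\delta nr/a$ for $0<\delta\le a$. By convexity,
$$M^-(0)\ge\frac{L^-(0)-L^-(-\delta)}\delta\ge\frac{L^+(0)-L^+(-\delta)-2q}\delta\ge M^+(-\delta)-\frac{2q}\delta .$$
Take $\delta=a/(4n)$. Since $q/a\le6nK/h_*$, our choice of $r$ gives
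$$\frac{M^+(0)-M^-(0)}r\le\frac14+\frac{8qn}{ar}\le\frac12 .$$
Hence there is $u_0\in(0,r)$ at which the expected total spins under the two boundary conditions differ by at most $1/2$.

Now consider the window of length $T$ with a plus wall on the right. The slices $\sigma(u)$ form a Markov chain in $u$, whose transitions do not depend on the left wall. Suppose that $(j+1)r\le T$. By (F1), the conditional law of $\sigma(jr+u_0)$ given any value of $\sigma(jr)$ lies between the two slice laws considered above. A monotone coupling shows that it is within total variation $1/4$ of the upper one.

Each complete interval of length $r$ therefore contracts total variation by a factor of at least $2$. There are $\lfloor T/(2r)\rfloor$ such intervals before time $T/2$. The resulting bound does not depend on $h$, which proves the lemma.
\end{proof}

\end{document}
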